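\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ACA}{\mathsf{ACA}_0}
\newcommand{\RFN}{\mathsf{RFN}}
\newcommand{\Con}{\mathsf{Con}}
\newcommand{\ZZ}{\mathsf{Z}}
\newcommand{\ctx}{\mathrm{ctx}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\B}{\mathfrak{B}}

\title{A Reflection Calculus for Full Second-Order Arithmetic:\\ Reduction Properties and Linearity of Consistency Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We introduce a reflection calculus whose formulas denote fragments of second-order arithmetic with dependent choice. Its main operator is a syntactic reflection principle that transfers true formulas from several nested $\omega$-models at once. We prove reduction properties for all formulas of the calculus and show that the theories they denote are pre-well-ordered by consistency strength. The ordering is decidable, the theory in position $\alpha$ has proof-theoretic ordinal $\varepsilon_\alpha$, and the order type is the proof-theoretic ordinal of $\ZZ_2$. This extends to full second-order arithmetic the analyses of Peano arithmetic by Beklemishev and of bar induction by Pakhomov and Lazar.
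\end{abstract}

\section{Introduction}

Beklemishev's analysis of Peano arithmetic \cite{B03,B04} extracts $\varepsilon_0$ from a family of theories. One closes a weak base under unions and reflection principles and proves two facts. Each member of the family is conservative over reflection principles for weaker members, and any two members are comparable in consistency strength. The family is then its own ordinal notation system.

Pakhomov and Lazar \cite{PL} recently proved both facts for a family of fragments of bar induction. They propose that this is an instance of a general pattern. Sufficiently many natural operators on the fragments of a natural theory $T$ should generate a family that is well-ordered by consistency strength, and its order type should be the proof-theoretic ordinal of $T$. As a next step they suggest a calculus that includes $\beta$-model reflection and has reduction properties.

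We establish the pattern for full second-order arithmetic. Let $\ZZ$ be $\ACA$ together with, for every $m$, the statement that each set belongs to a coded $\beta_m$-model. This is $\ZZ_2$ with dependent choice. It is $\Pi^1_4$-conservative over $\ZZ_2$, and its $m$-th axiom is $\Pi^1_4$-conservative over $\Pi^1_m\text{-}\mathsf{CA}_0$ \cite[VII.6 and VII.7]{Si}.

Our starting point is that $\beta_m$-correctness follows from a consistency statement. A coded $\omega$-model $M$ is a $\beta_m$-model as soon as the $\Pi^1_m$ formulas true in $M$ are consistent with the $\Sigma^1_m$ formulas true in the universe. We therefore work with finite chains of $\omega$-models and with one kind of operator. It says that it is consistent to have a new chain, with given properties, whose members satisfy the truths of prescribed complexities from the members of the old chain. A formula $A$ of the calculus is an arbitrary finite nesting of such operators, and it denotes a theory $A^*$. The union of these theories is $\ZZ$. Among them are $\mathsf{ACA}$, $\Pi^1_1\text{-}\mathsf{CA}_0$, $\Pi^1_2\text{-}\mathsf{CA}_0$ and all the theories of strong $\Sigma^1_m$ dependent choice, and the family is closed under uniform $\Pi^1_n$-reflection.

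Write $\RFN(T)$ for uniform $\Pi^1_1$-reflection over $T$, and $|T|$ for the $\Pi^1_1$ proof-theoretic ordinal of $T$.

\begin{theorem}\label{thm:A}
For any formulas $A$ and $B$ exactly one of the following holds, and it is decidable which:
\begin{enumerate}
\item $B^*\vdash\RFN(A^*)$;
\item $A^*\vdash\RFN(B^*)$;
\item $\ACA$ proves $\Con(A^*)\leftrightarrow\Con(B^*)$ and $\RFN(A^*)\leftrightarrow\RFN(B^*)$.
\end{enumerate}
In particular the theories $A^*$ are pre-well-ordered by consistency strength.
\end{theorem}

\begin{theorem}\label{thm:B}
A theory in position $\alpha$ of this ordering has proof-theoretic ordinal $\varepsilon_\alpha$. It has the same $\Pi^1_1$ theorems as $\ACA$ with $\RFN$ for the theories in earlier positions. The order type of the whole ordering is $|\ZZ_2|$.
\end{theorem}

Thus the ordering has no gaps: every $\varepsilon$-number below $|\ZZ_2|$ is the ordinal of a theory in the family.

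\subsection{On earlier work and the method}

Walsh \cite{W} showed that all $\Pi^1_1$-sound c.e.\ extensions of $\ACA$ are pre-well-ordered by reflection strength if true $\Sigma^1_1$ sentences may be used for free. Theorem~\ref{thm:A} says that on our family no such oracle is needed. Conservation theorems for $\beta_m$-model reflection are known (see Suzuki \cite{Su} and the references there), but they reduce it to iterated $\beta_m$-model reflection. Ours descend to syntactic reflection. Ordinal analyses by cut elimination have been given by Rathjen \cite{R} for parameter-free $\Pi^1_2$-comprehension, and by Arai \cite{Ar} and Towsner \cite{T} at the level of $\ZZ_2$. We do not use these analyses, and we do not compare our notations with theirs. As in \cite{PL}, well-foundedness comes from the soundness of the theories.

Our first reduction lemma follows Beklemishev's, with a proof by Avigad's method \cite{Av}. The second adapts the forcing argument of \cite[Section~5]{PL}. The plan of the linearity proof also comes from \cite{PL}: if all approximations of a formula hold in a model, one finds a point at which the formula itself holds. The finite Kripke models used there are replaced by an infinite tree, built with the amalgamation step of Keisler's sandwich theorem \cite{K}. The laws of this tree extend those of Carlson's patterns \cite{C}, and we describe it by parents, as is done for Bashicu matrices \cite{H}. The main combinatorial work is the substitute for finiteness in Subsection~\ref{sub:routes} and the counting argument of Lemma~\ref{lem:limI}.

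\section{A modal framework for second-order arithmetic}

We write $\Pi_m,\Sigma_m$ for $\Pi^1_m,\Sigma^1_m$, allowing number quantifiers within the quantifier blocks. The class $\Pi_0$ consists of the arithmetical formulas. We treat $\ACA$ as a single sentence, and $n$ may stand for a tuple of numbers. A \emph{coded model} is a set $M$ whose columns form an $\omega$-model of $\ACA$. We write $X\in M$ if $X$ is a column, and $M\models\varphi$ for the relativization of $\varphi$, which is arithmetical. By cut elimination, for each formula $\psi(n)$ without free set variables,
\begin{equation}\label{eq:con}
\ACA\vdash\forall M\,\forall n\,\big(M\models\psi(n)\to\Con(\psi(\dot n))\big).
\end{equation}
In model-theoretic arguments, models are countable and need not be $\omega$-models. Embeddings always preserve arithmetical formulas with parameters.

\subsection{Formulas and their interpretation}

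\begin{definition}
A \emph{formula} is a finite rooted tree with the following data. Each edge is an $\in$-edge or a $\Diamond$-edge, and at most one $\in$-edge leaves any node. Write $a\le x$ if $a$ is on the path from the root to $x$. The \emph{context} $\ctx(x)$ is the set of $a<x$ such that the edge leaving $a$ towards $x$ is an $\in$-edge.

A \emph{world} is a maximal path of $\in$-edges, possibly a single node. Its last node is its \emph{top}. Each world other than the root world is entered by a $\Diamond$-edge from a node $y$, its \emph{seat}. For each node $x$ of such a world and each $a\in\ctx(y)\cup\{y\}$, a natural number $K(a,x)$ is given, the \emph{rank} from $a$ to $x$.

A world with seat $y$, together with everything above it, is a \emph{diamond at $y$}. Its \emph{degree} is the largest of the ranks $K(y,x)$.
\end{definition}

A node stands for a universe of sets, and its context for a chain of coded models in that universe. In a sentence attached to a node $z$ we use constants $M_a$ for $a\in\ctx(z)$. The expressions $a\models\varphi$ and $X\in a$ refer to $M_a$ if $a\in\ctx(z)$, and to the whole universe if $a=z$.

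\begin{definition}
We define sentences by recursion from the leaves. For a node $x$, the sentence $[x]$ says that $\ACA$ holds, that the $M_a$ for $a\in\ctx(x)$ are coded models each belonging to the next, and that $[D]$ holds for each diamond $D$ at $x$. For a world $W=(x_1,\dots,x_j)$, the sentence $[W]$ is $\bigwedge_i x_i\models[x_i]$, attached to $x_j$. For a diamond $D$ with seat $y$ and world $W$, let $[D]$ be the scheme
\begin{equation}\label{eq:dia}
\begin{aligned}
\forall n\,\forall\vec X\,\Big(&\theta(n,\vec X)\wedge\bigwedge_{a,x}a\models\varphi_{a,x}(n,X_a)\ \to\\
&\Con\big([W]+\exists\vec X\in x_1\,\big(\theta(\dot n,\vec X)\wedge\bigwedge_{a,x}x\models\varphi_{a,x}(\dot n,X_a)\big)\big)\Big).
\end{aligned}
\end{equation}
Here $a$ ranges over $\ctx(y)\cup\{y\}$, $x$ ranges over $W$, and $X_a\in a$ in the premise. The formula $\theta$ is arithmetical and may contain the constants. The \emph{test} $\varphi_{a,x}$ is any $\Pi_{K(a,x)}$ formula.

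If $A$ has root world $W=(c_0,\dots,c_\ell)$, we put $[A]=[W]$ and
\[A^*=\{\psi\mid [A]\vdash c_0\models\psi\}.\]
\end{definition}

Since $\theta$ can say that $X_a$ codes several sets, a test may have any finite number of parameters from $a$, including constants.

Over $\ACA$ the scheme \eqref{eq:dia} is equivalent to one of its instances, and we identify $[D]$ with that instance. To see this, merge the tests of rank $0$ into $\theta$, take the other tests to be universal formulas, and take $\theta$ to be a universal $\Pi^0_2$ formula. The last choice suffices because each arithmetical formula is provably of the form $\exists Y\pi$ with $\pi\in\Pi^0_2$, and $Y$ can be absorbed into $X_y$. A diamond of degree $k$ is a $\Pi_{k+1}$ sentence.

Given an embedding $f$ of $\M$ into $\N$, we say that $\M$ \emph{certifies} $\N$ if $\N\models\psi(fn)$ implies $\M\models\Con(\psi(\dot n))$, for all formulas $\psi$ without free set variables.

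\begin{lemma}\label{lem:wit}
Let $D$ be as in \eqref{eq:dia}, and let $\M\models\ACA$ interpret the constants by a chain of coded models. Then $\M\models[D]$ if and only if there are $\N\models[W]$ and an embedding of $\M$ into the model $x_1$ of $\N$, preserving the constants, such that $\M$ certifies $\N$ and each $\Pi_{K(a,x)}$ formula true of parameters in $a$ is true of their images in $x$.
\end{lemma}

\begin{proof}
Given $\N$, the theory in the conclusion of any instance with true premise holds in $\N$, so $\M$ regards it as consistent.

Conversely, name the elements of $\M$. Consider the theory consisting of $[W]$, the arithmetical diagram of $\M$, the statements that the named sets lie in $x_1$, the required transfers of $\Pi_{K(a,x)}$ formulas, and every $\psi(n)$ such that $\M$ regards $\psi(\dot n)$ as logically valid. If a finite part were inconsistent, $\M$ would refute the conclusion of an instance of \eqref{eq:dia} with true premise. Any model of this theory is as required.
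\end{proof}

\begin{lemma}\label{lem:idle}
Let $D$ be a diamond at $y$ and let $c\in\ctx(y)$.
\begin{enumerate}
\item If all ranks from $c$ in $D$ are $0$, then $[D]$ implies the sentence obtained by deleting $c$ from all contexts.
\item The truth of $[D]$ is unchanged if $M_c$ is replaced by another code for the same family of sets, lying in the later models of the chain.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction from the leaves, a witness from Lemma~\ref{lem:wit} is also a witness for the modified diamond.
\end{proof}

\subsection{The range of the calculus}

Add a new root $y$ to a formula $A$, with a $\Diamond$-edge to the old root $c_0$. If $K(y,c_0)=n-1$ and the other new ranks are $0$, the result denotes $\ACA+\Pi^1_n\text{-}\RFN(A^*)$. For $n=1$ we call this formula $\Diamond A$. Identifying the roots of two formulas with one-node root worlds gives the union of their theories. A single $\in$-edge denotes $\mathsf{ACA}$ by \cite[Section~5]{PL}.

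For $m\ge1$, let $S_m$ be the following formula. The root $y$ carries one diamond, with world $(x_1,x_2)$ and $K(y,x_2)=m+1$. The node $x_2$ carries one diamond, with a single node $t$ and with $K(x_1,t)=m$ and $K(x_2,t)=m-1$. The remaining rank is $0$.

\begin{proposition}\label{prop:range}
Every $A^*$ is a subtheory of $\ZZ$. The theory $S_m^*$ is $\ACA$ plus the statement that each set belongs to a coded $\beta_m$-model. Hence the union of the theories $A^*$ is $\ZZ$.
\end{proposition}

\begin{proof}
Let $N$ exceed all ranks in $A$. We show, by induction from the leaves, that $\ZZ$ proves the following: if the $M_a$ for $a\in\ctx(y)\cup\{y\}$ form a chain of $\beta_N$-models, then $M_y\models[y]$.

Take a diamond at $y$ and an instance whose premise holds in $M_y$. Interpret its world by a chain of $\beta_N$-models containing $M_y$. These satisfy the tests by absoluteness, and the last of them satisfies $[W]$ by the induction hypothesis. The conclusion follows by \eqref{eq:con}. Now let $\psi\in A^*$. Taking $N$ also above the complexity of $\psi$, we find in $\ZZ$ that $\psi$ holds in a $\beta_N$-model, and hence is true.

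For $S_m$ we use Lemma~\ref{lem:wit}. A $\Pi_m$ formula true in $x_1$ holds in $t$. It cannot fail in $x_2$, because $\Sigma_m$ formulas pass from $x_2$ to $t$. So $x_1$ is a $\beta_m$-model in $x_2$. For a set $X$ of the root, $x_2$ therefore satisfies the $\Sigma_{m+1}$ statement that $X$ is in a $\beta_m$-model. As $\Pi_{m+1}$ formulas pass from the root to $x_2$, this statement holds in the root.

Conversely, let $M_1\in M_2$ be $\beta_m$-models containing the given parameters. True $\Pi_{m+1}$ formulas hold in $M_2$. The inner diamond holds in $M_2$ by \eqref{eq:con}, with $M_2$ itself serving as $t$. A second use of \eqref{eq:con} gives the outer diamond.
\end{proof}

\section{Reduction properties}

Let $A$ have root world $c_0,\dots,c_\ell$, and let $k$ be the largest degree of a diamond at $c_\ell$, with $k=0$ if there is none. We distinguish three types. For the first two we define \emph{reducts} $A[n]$.

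\medskip\noindent\textbf{Type I: $k\ge1$.} Let $\Delta_0$ be the set of diamonds at $c_\ell$ of degree less than $k$. For a diamond $D$ at $c_\ell$ of degree $k$, call a node $x$ of its world a \emph{target} if $K(c_\ell,x)=k$. Obtain $D^n$ from $D$ by lowering these ranks to $k-1$ and attaching a copy of $\Delta_n$ to each target $x$. In this copy $x$ plays the role of $c_\ell$, the nodes $c_0,\dots,c_{\ell-1}$ keep their roles, and all ranks from other nodes of $\ctx(x)$ are $0$. Let $\Delta_{n+1}$ consist of $\Delta_n$ and all the $D^n$. The formula $A[n]$ is $A$ with the diamonds at $c_\ell$ replaced by $\Delta_n$.

\medskip\noindent\textbf{Type II: $k=0$ and $\ell\ge1$.} Delete $c_\ell$. Replace each diamond $D$ at $c_\ell$, with world $x_1,\dots,x_j$, by a diamond $D^n$ at $c_{\ell-1}$ with world $c',x_1,\dots,x_j$. The new node $c'$ carries no diamonds, $K(c_{\ell-1},c')=n$, and the other ranks into $c'$ are $0$. The ranks from $c_0,\dots,c_{\ell-1}$ to $x_1,\dots,x_j$ are unchanged. In the diamonds at $x_1,\dots,x_j$, the node $c'$ takes over the role of $c_{\ell-1}$. Finally, add at $c_{\ell-1}$ a diamond $E^n$ consisting of such a node $c'$ alone. The result is $A[n]$.

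\medskip\noindent\textbf{Type III: $k=\ell=0$.} Deleting the root leaves formulas $A_1,\dots,A_j$, the \emph{bodies} of $A$, where $j\ge0$. We have $A^*=\ACA+\RFN(A_1^*)+\dots+\RFN(A_j^*)$.

\medskip
Passing to a reduct lowers the pair $(\ell,k)$ lexicographically. The sentences $[A[n]]$ increase in strength with $n$.

\begin{lemma}\label{lem:redI}
If $A$ has type I, every $\Pi_k$ consequence of $[A]$ is a consequence of some $[A[n]]$.
\end{lemma}

\begin{proof}
Let $T$ be the union of the $[A[n]]$, and let $\M\models T$. We find a model of $[A]$ that extends $\M$ and preserves $\Pi_{k-1}$ formulas, hence also $\Sigma_k$ formulas.

The theory $T$ is $\Pi_{k+1}$-axiomatized. So its models are closed under unions of chains of $\Pi_{k-1}$-preserving extensions. Thus $\M$ has such an extension $\M'\models T$ that is existentially closed: a $\Sigma_k$ formula with parameters holds in $\M'$ if it holds in some further such extension. By compactness, each $\Pi_k$ formula true in $\M'$ follows in $T$ from a $\Pi_{k-1}$ formula true in $\M'$, possibly with more parameters.

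Let $D$ have degree $k$, and take an instance whose premise holds in $\M'$. Choose a true $\Pi_{k-1}$ formula $\chi$ and a number $n$ such that $[A[n]]$ and $\chi$ imply all the tests from $c_\ell$ to targets. Apply $D^n$ in $\M'$. Use $\chi$ as the test for each target, keep the other tests, and add to $\theta$ the conjuncts of $[A[n]]$ that concern only $c_0,\dots,c_{\ell-1}$. These conjuncts are arithmetical in the constants.

In the theory whose consistency is obtained, each target satisfies $\chi$ and, by Lemma~\ref{lem:idle}(1), also $[A[n]]$. So it satisfies its original test. This argument is uniform in the number parameters, and it gives the conclusion of the instance of $D$.
\end{proof}

\begin{lemma}\label{lem:redII}
If $A$ has type II and $[A]\vdash c_{\ell-1}\models\psi$, then some $[A[n]]$ proves $\psi$.
\end{lemma}

\begin{proof}
Let $\M$ satisfy all the $[A[n]]$. We find a model of $[A]$ in which $c_{\ell-1}$ is $\M$. The diamonds $E^n$ give full uniform reflection over $\ACA$, so $\M$ has full induction.

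Force with finite sequences of sets, in the sense of $\M$, ordered by extension. A generic filter gives a set $G$ whose columns are the sets of $\M$. For each arithmetical formula in $G$, the forcing relation is definable in $\M$. Such formulas satisfy the least number principle. Indeed, below a condition forcing $\exists i\,\eta(i)$, take the least $i$ such that some extension forces $\eta(i)$; that extension forces $i$ to be least. Hence the sets arithmetical in $G$ form a model $\M'$ of $\ACA$. We interpret $M_{c_{\ell-1}}$ as $G$.

Let $D$ be a diamond at $c_\ell$, and take an instance whose premise holds in $\M'$. The tests from $c_\ell$ have rank $0$, so we merge them into $\theta$. Replace $X_{c_\ell}$ by its definition from $G$. Then $\theta$ becomes an arithmetical formula $\theta'(G)$ with parameters from $\M$, and some condition $p$ forces it. Choose $m$ such that ``$p$ forces $\theta'$'' is $\Pi_m$. Apply $D^m$ in $\M$, with this statement as the test from $c_{\ell-1}$ to $c'$, and with the original tests from $c_0,\dots,c_{\ell-1}$ to $x_1,\dots,x_j$.

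Argue in the theory whose consistency is obtained. The model $x_1$ satisfies $\ACA$ and contains a code for $c'$. It therefore contains an enumeration $G'$ of $c'$ that extends $p$ and meets the dense sets needed for the truth lemma for $\theta'$. So $\theta'(G')$ holds. Also $x_1$ contains the set defined from $G'$ as $X_{c_\ell}$ was from $G$. By Lemma~\ref{lem:idle}(2) we may use $G'$ as the code of $c'$. This interprets the theory in the conclusion of our instance, uniformly in the number parameters. So $\M'\models[D]$.
\end{proof}

\begin{corollary}\label{cor:red}
If $A$ has type I or II, each $\Pi^1_1$ theorem of $A^*$ is a theorem of some $A[n]^*$.
\end{corollary}

\section{Model constructions}

We associate with each formula $B$ a computable tree $U(B)$. Its nodes describe the models that can be built from a model of $B$ by compactness. Derivability between formulas will be defined by maps into this tree.

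\subsection{Flows}

Consider a rooted tree in which some edges are $\in$-edges. A \emph{source} is a pair $(a,u)$ with $a=u$ or $a\in\ctx(u)$. We write $u\wedge y$ for the earlier of two comparable nodes, and $x^-$ for the predecessor of $x$.

A \emph{model of the tree} assigns a model $\M_x\models\ACA$ to each node and an embedding to each edge. For an $\in$-edge from $a$ to $a'$, the model $\M_a$ must be coded by a set $M_a$ of $\M_{a'}$, and the embedding must be the inclusion. Put $\M_{a,a}=\M_a$. For $a\in\ctx(u)$, let $\M_{a,u}$ be the model coded by the image of $M_a$ in $\M_u$.

For $u\le x$, the \emph{flow} $(a,u)\to_m x$ is \emph{true} if each $\Pi_m$ formula true of parameters in $\M_{a,u}$ is true of their images in $\M_x$. We abbreviate $(a,a)\to_m x$ to $a\to_m x$. True flows obey the following laws.
\begin{itemize}
\item[(F1)] Always $(a,u)\to_0x$ and $x\to_m x$. If $(a,u)\to_m x$, then $(a,u')\to_{m'}x$ for $a\le u'\le u$ and $m'\le m$.
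\item[(F2)] If $(a,u)\to_m y\to_m x$, then $(a,u)\to_m x$. If moreover $a<u=y$, then $(a,x)\to_m x$.
\item[(F3)] If $(a,u)\to_{m+1}x$, $y\to_m x$ and $a\le y$, then $(a,u\wedge y)\to_{m+1}y$.
\end{itemize}
For (F1), note that $\M_{a,u}$ grows elementarily with $u$. For the second part of (F2), note that the passage of a $\Pi_m$ formula from a coded model to the universe is itself a $\Pi_m$ statement. For (F3), note that $y\to_m x$ makes $\Pi_{m+1}$ formulas pass down from $\M_x$ to $\M_y$.

Call any relation satisfying (F1)--(F3) a \emph{flow relation}. In a flow relation, the nodes $a$ with $a\to_m x$ form a chain under $\to_m$, by (F3). We call it the \emph{$m$-chain} of $x$. Its last node before $x$, if there is one, is the \emph{$m$-parent} $p_m=p_m(x)$. In particular $p_0=x^-$. For $m\ge1$, let $\nu_m=\nu_m(x)$ be the last $u$ with $(p_m,u)\to_m x$. We call $(p_m,\nu_m)$ the \emph{$m$-parent source} of $x$. By (F2) and (F3), for $a<x$ and $m\ge1$,
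\begin{equation}\label{eq:par}
(a,u)\to_m x\iff \big(a=p_m\text{ and }u\le\nu_m\big)\text{ or }\big(a<p_m\text{ and }(a,u\wedge p_m)\to_m p_m\big).
\end{equation}
Whenever $p_{m+1}$ exists, so does $p_m$, and
\begin{equation}\label{eq:wf}
p_{m+1}\le p_m,\qquad (p_{m+1},\nu_{m+1}\wedge p_m)\to_{m+1}p_m,\qquad \nu_{m+1}\le\nu_m\text{ if }m\ge1\text{ and }p_{m+1}=p_m.
\end{equation}

\begin{lemma}\label{lem:ext}
Add a leaf $x$ to a tree with a flow relation, and choose parent sources for $x$ that satisfy \eqref{eq:wf}. Then \eqref{eq:par}, together with the flows $(a,u)\to_0x$ and $x\to_mx$, extends the relation to a flow relation.
\end{lemma}

\begin{proof}
Let $(a,u)\to_{m+1}x$ with $a<x$. By \eqref{eq:par}, \eqref{eq:wf} and the laws below $x$, we have $(a,u\wedge p_m)\to_{m+1}p_m$. This gives $(a,u)\to_m x$ when $a<p_m$. When $a=p_m$, the same flow follows from the last clause of \eqref{eq:wf}. So (F1) holds. If $y<x$ and $y\to_m x$, then $y\to_m p_m$. So (F3) at $x$ follows from (F3) at $p_m$, and (F2) at $x$ follows from (F2) at $p_m$ and \eqref{eq:par}.
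\end{proof}

The \emph{flows of a formula} $B$ form the least flow relation that contains $(a,y)\to_{K(a,x)}x$ for each given rank, where $y$ is the seat of the world of $x$. Let $\mu$ be the largest rank in $B$, or $0$ if there is none. No flow of $B$ from a node $a<x$ to $x$ has rank above $\mu$. The flows of $B$ satisfy one more law.
\begin{itemize}
\item[(F4)] If $(a,u)\to_m x$ and the edge leaving $u$ towards $x$ is an $\in$-edge to $u'$, then $(a,u')\to_m x$.
\end{itemize}
Indeed, by induction on derivations, each flow into $x$ follows by (F1) from a flow $(a,u)\to_m x$ in which $u=x$ or $u$ is left towards $x$ by a $\Diamond$-edge.

A \emph{model of $B$} is a model of its tree in which each $\M_x$ satisfies $[x]$, the flows of $B$ are true, and each seat certifies the tops of its worlds. By Lemma~\ref{lem:wit}, each model of $[B]$ expands to a model of $B$. We view a model of $B$ as one many-sorted structure. Its elementary extensions are again models of $B$.

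\subsection{The tree $U(B)$}

The nodes of $U(B)$ are called \emph{positions}. Each position $q$ has a \emph{kind} $\kappa(q)\in B$ and a \emph{spine}. The spine is an increasing sequence of positions $q[b]$, for $b\le\kappa(q)$, that ends in $q$. We call $z$ a \emph{copy} of $a$ if $a\to_m z$ for all $m$. In particular each position is a copy of itself.

\begin{definition}
The kind of the root of $U(B)$ is the root of $B$. A position $q$ has one successor $r$ for each of the following moves.

\emph{Forward move to $t$,} where $t$ is a child of $\kappa(q)$. The new edge has the type of the edge into $t$. We put $\kappa(r)=t$, and the spine of $r$ extends that of $q$. For each parent source $(p_m,\nu_m)$ of $t$ in $B$, the $m$-parent source of $r$ is $(r[p_m],r[\nu_m])$.

\emph{Return $(a,k)$,} where $k\ge1$, $a<q$ and $a\to_k q$, provided that the successor of $a$ on the $k$-chain of $q$ is not a copy of $a$. The new edge is of a third type. We put $\kappa(r)=\kappa(a)$, and $r[b]=a[b]$ for $b<\kappa(a)$. Let $\nu$ be last with $(a,\nu)\to_k q$. The $m$-parent source of $r$ is $(q,q)$ for $m<k$, and $(a,\nu)$ for $m\ge k$. We call $a$ the \emph{original} of $r$ and $\nu$ its \emph{version}.
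\end{definition}

A simultaneous induction shows that \eqref{eq:wf} holds at each move, so that Lemma~\ref{lem:ext} applies, and that spines have the following properties. The position $q[b]$ has kind $b$, and its spine is an initial part of the spine of $q$. For $b<\kappa(q)$, the edge leaving $q[b]$ towards $q$ is the forward move towards $\kappa(q)$. The map $b\mapsto q[b]$ preserves flows. For the last property, use \eqref{eq:par} at forward moves and (F2) at returns.

The law (F4) also holds in $U(B)$. By \eqref{eq:par} it suffices that each $\nu_m(r)$ is $r$ or is left towards $r$ by an edge that is not an $\in$-edge. This follows from (F4) in $B$ at forward moves, and from the induction hypothesis at returns.

\begin{lemma}\label{lem:copy}\leavevmode
\begin{enumerate}
\item If $a\to_m z$ with $m>\mu$, then $a$ is obtained from $z$ by repeatedly passing to the original. So $z$ is a copy of $a$, it has the same kind, and $z[b]=a[b]$ for $b<\kappa(a)$.
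\item If $(a,u)\to_k q$ with $k\ge1$, then there is $z$, at most one move after $q$, such that $q\to_{k-1}z$ and $(a,u)\to_m z$ for all $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By induction, every return $(a,k)$ has $k\le\mu$, since otherwise the successor of $a$ on the $k$-chain is a copy of $a$. So for $m>\mu$ only returns have an $m$-parent, and it is the original.

(2) If $a=q$, take $z=q$. Otherwise let $x$ be the successor of $a$ on the $k$-chain of $q$. If $x$ is not a copy of $a$, make the return $(a,k)$. If it is, then $x$ is a return with original $a$ and some version $\nu<x$, and $(a,\nu)$ is its $k$-parent source. By (F3) we have $(a,u\wedge x)\to_k x$, so $u\le\nu$. Hence $(a,u)\to_m x$ for all $m$. Repeat the argument with $(x,x)$ in place of $(a,u)$, and use (F2).
\end{proof}

We refer to an application of Lemma~\ref{lem:copy}(2) as \emph{going back} to $(a,u)$.

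Put $s(q)=q$ if an $\in$-edge leaves $\kappa(q)$. If $\kappa(q)$ is the top of a world with seat $y$, put $s(q)=q[y]$. If $\kappa(q)$ is the top of the root world, $s(q)$ is undefined.

\begin{definition}
A \emph{realization} of $A$ in $U(B)$ is a weakly order-preserving map $h$ from the nodes of $A$ to positions such that:
\begin{itemize}
\item[(R1)] $h(a)\in\ctx(h(a'))$ for each $\in$-edge from $a$ to $a'$;
\item[(R2)] $(h(a),h(y))\to_{K(a,x)}h(x)$ for each given rank, where $y$ is the seat of the world of $x$;
\item[(R3)] if $x$ is the top of a world with seat $y$, then $s(h(x))$ is defined and $h(y)\le s(h(x))$.
\end{itemize}
We write $A\preceq B$ if there is such a map.
\end{definition}

The flows of $U(B)$ pull back along $h$ to a flow relation on $A$. So a realization preserves all flows of $A$.

\begin{proposition}[Soundness]\label{prop:sound}
If $A\preceq B$, then $\ACA$ proves that $\Con(B^*+\sigma)$ implies $\Con(A^*+\sigma)$ for every $\Sigma^1_1$ sentence $\sigma$.
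\end{proposition}

\begin{proof}
Start with a model of $B$ whose root satisfies $\sigma$. For the finitely many positions $q$ at or below the range of the realization $h$, we construct models $\B_q$ of $B$. Let $\M_q$ be the component of $\B_q$ at $\kappa(q)$. We maintain two conditions.
\begin{itemize}
\item[(a)] The $\M_q$ form a model of the tree, in which the flows of $U(B)$ are true.
\item[(b)] For $b\le\kappa(q)$ there is an elementary embedding of $\B_{q[b]}$ into $\B_q$. The embedding of $\M_{q[b]}$ into $\M_q$ is its restriction, followed by the embedding from $b$ to $\kappa(q)$ in $\B_q$. For $b\in\ctx(\kappa(q))$, the image of $M_{q[b]}$ in $\M_q$ is the constant $M_b$.
\end{itemize}
By \eqref{eq:par}, only the flows from parent sources need checking. At a forward move from $q$ to $r$, take $\B_r=\B_q$. These flows are then true by (b), since the flows of $B$ are true in $\B_r$.

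Let $r$ be a return $(a,k)$ from $q$, with version $\nu$. Take the elementary diagram of $\B_a$. Add the statements that the component $\kappa(a)$ satisfies the elementary diagram of $\M_{a,\nu}$ and the $\Pi_{k-1}$ diagram of $\M_q$. Identify names along the embeddings $\M_a\to\M_{a,\nu}\to\M_q$. This theory is consistent. A finite part of the $\Pi_{k-1}$ diagram of $\M_q$ gives a $\Sigma_k$ formula over $\M_{a,\nu}$, which is true there because $(a,\nu)\to_k q$. So each finite part of the two added diagrams can be satisfied in $\M_{a,\nu}$, and hence in its elementary submodel $\M_a$. Let $\B_r$ be a model of the theory. Then (a) and (b) hold.

If $u\le s(q)$, then $\M_u$ certifies $\M_q$. Indeed, if $s(q)=q$, then $\M_q$ certifies itself by \eqref{eq:con}. Otherwise $\M_{s(q)}$ certifies $\M_q$ by (b). In both cases the consistency statements pass down to $\M_u$.

Now $\M_{h(x)}\models[x]$ for all nodes $x$ of $A$, where $M_a$ is interpreted by the image of $M_{h(a)}$. This is proved by induction from the leaves. For a world $W=(x_1,\dots,x_j)$, the model $\M_{h(x_j)}$ interprets each $x_i$ by an elementary extension of $\M_{h(x_i)}$, so it satisfies $[W]$. By (R2), (R3) and Lemma~\ref{lem:wit}, the corresponding diamond holds at its seat. For the root world we obtain a model of $[A]$. Its first member satisfies $\sigma$, since embeddings preserve $\Sigma^1_1$ sentences.

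The construction uses finitely many applications of the completeness theorem, to theories arithmetical in the elementary diagrams already obtained. It can therefore be carried out in $\ACA$.
\end{proof}

\subsection{Routes}\label{sub:routes}

A branch of $U(B)$ may contain long detours. We show that they can be removed without loss. Fix a position $e$, and call the positions before $e$ \emph{old}.

\begin{definition}
The \emph{route} $w(r)$ of a position $r\ge e$ is the following word. The route of $e$ is empty. For $r>e$:
\begin{itemize}
\item if $r$ is a forward move to $t$, then $w(r)=w(r^-)\,t$;
\item if $r$ is a return with original $a\ge e$, then $w(r)=w(a)$;
\item if $r$ is a return $(a,k)$ with $a$ old and version $\nu$, then $w(r)=w(r')\,(a,\nu\wedge e,k)$. Here $r'$ is the first position on the $k$-chain of $r^-$ that is not old.
\end{itemize}
A position $x$ \emph{follows} the empty route if it is a copy of $e$. It follows $w\,t$ if it is a copy of the forward move to $t$ from a follower of $w$. It follows $w\,(a,u,k)$ if $(a,u)\to_m x$ for all $m$, and $x'\to_{k-1}x$ for some follower $x'$ of $w$.
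\end{definition}

A copy of a follower is a follower. We say that $w$ \emph{leads to} $w'$ with rank $m$ if, for each follower $x$ of $w$, there is a follower $x'$ of $w'$ with $x\to_m x'$.

\begin{lemma}\label{lem:follow}
Let $r\ge e$ and $k\ge1$, and let $x$ follow $w(r)$.
\begin{enumerate}
\item We have $\kappa(x)=\kappa(r)$. If $r[b]$ is old, then $x[b]=r[b]$. Otherwise $x[b]$ follows $w(r[b])$, and $w(r)$ is $w(r[b])$ followed by the nodes after $b$ up to $\kappa(r)$.
\item If $e\le p$ and $p\to_k r$, then $w(p)$ leads to $w(r)$ with rank $k$, and $w(r)$ leads to $w(p)$ with rank $k-1$.
\item If $(a,u)\to_k r$ with $u\le e$, then $(a,u)\to_k x$. If $a$ is old and $(a,r)\to_k r$, then $(a,x)\to_k x$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $r$. Part (1) follows directly from the definitions and Lemma~\ref{lem:copy}(1). For $r=e$, part (2) is trivial and part (3) follows from (F2). Let $r>e$.

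(2) By composition we may assume that $p=p_k(r)$. Suppose that $r$ is a forward move, so that $p=r[b]$ for some $b$. From a follower of $w(p)$, the forward moves from $b$ to $\kappa(r)$ reach a follower of $w(r)$ with rank $k$. From a follower $x$ of $w(r)$, go back to $x[b]$.

Suppose that $r$ is a return $(a,k')$ with version $\nu$. If $k\ge k'$, then $p=a$ and the two routes coincide. So let $k<k'$, in which case $p=r^-$. If $a\ge e$, then $w(r)=w(a)$, and we apply the induction hypothesis to $a\to_{k'}r^-$.

If $a$ is old, we apply the induction hypothesis to $r'\to_{k'}r^-$. From a follower of $w(r^-)$ we reach a follower $x'$ of $w(r')$ with rank $k'-1$. We have $(a,\nu\wedge e)\to_{k'}r'$ by (F3), and so $(a,\nu\wedge e)\to_{k'}x'$ by (3) for $r'$. Going back to this source gives a follower of $w(r)$ with rank $k'-1\ge k$. In the other direction, a follower $x$ of $w(r)$ has $x'\to_{k'-1}x$ for some follower $x'$ of $w(r')$. Go back to $x'$, with rank $k'-2\ge k-1$. From there reach a follower of $w(r^-)$ with rank $k'$.

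(3) Let $p=p_k(r)$. Suppose first that $p\ge e$. By \eqref{eq:par}, the hypothesis of (3) holds for $p$ in place of $r$. By (2), $x\to_{k-1}x'$ for some follower $x'$ of $w(p)$. The conclusion holds for $x'$ by induction, and so for $x$ by (F3).

Suppose now that $p$ is old. By \eqref{eq:par} and (F2), it suffices to show that $(p,\nu_k(r)\wedge e)\to_k x$, and that $(p,x)\to_k x$ if $\nu_k(r)=r$. If $r$ is a forward move, both follow from (1), because the spine of $x$ preserves the flows of $B$. If $r$ is a return, then $p$ is its original and $\nu_k(r)<r$ is its version. The claim is then part of the definition of a follower.
\end{proof}

\begin{lemma}\label{lem:short}
If $e$ has depth $d$, every route has a follower at most $(d+1)(|B|+1)$ moves after $e$.
\end{lemma}

\begin{proof}
By induction on $r$, the route $w(r)$ has a follower at most one move per letter after $e$. For a letter $(a,u,k)$, use Lemma~\ref{lem:follow}(3) for $r'$ and go back. There are at most $|B|$ consecutive forward letters. So it suffices to show that the positions $a$ in the letters $(a,u,k)$ strictly decrease along a route.

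By induction, the old positions on the spine of any $r\ge e$ precede the position named in the last such letter of $w(r)$. Now let $w(r)=w(r')(a,u,k)$, and let $a'$ be the position in the last such letter of $w(r')$. The $k$-parent $p$ of $r'$ is old, and $a\le p$. If $r'$ is a forward move, then $p$ is on its spine, so $p<a'$. If $r'$ is a return, then $p=a'$ is its original, and $a\ne p$ by the proviso on returns. In both cases $a<a'$.
\end{proof}

\begin{proposition}[Simulation]\label{prop:sim}
Let $x$ follow $w(q)$. There is a weakly order-preserving map $g$ from the positions $r\ge q$ to positions, with $g(q)=x$, that sends each forward move to the same forward move. For all $r\ge q$ it has these properties:
\begin{itemize}
\item[(G1)] $g(r)$ follows $w(r)$, and $g(r)[b]=g(r[b])$ whenever $r[b]\ge q$;
\item[(G2)] if $(a,u)\to_k r$ and $a\ge q$, then $(g(a),g(u))\to_k g(r)$;
\item[(G3)] if $(a,u)\to_k r$ with $a$ old and $u\ge q$, then $(a,g(u))\to_k g(r)$;
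\item[(G4)] if $(a,u)\to_k r$ and $u\le e$, then $(a,u)\to_k g(r)$;
\item[(G5)] if $q\le u\le s(r)$, then $g(u)\le s(g(r))$; if $u\le e$ and $u\le s(r)$, then $u\le s(g(r))$.
\end{itemize}
\end{proposition}

\begin{proof}
Properties (G4) and (G5) follow from (G1) and Lemma~\ref{lem:follow}. We define $g$ by recursion. Only a return $r=(a,k)$, with version $\nu$, needs a definition. In each case we arrange that $g(r^-)\to_{k-1}g(r)$.

If $a\ge q$, go back from $g(r^-)$ to $(g(a),g(\nu))$, using (G2).

If $e\le a<q$, use Lemma~\ref{lem:follow}(2) to reach a follower of $w(a)$.

If $a$ is old, let $u=g(\nu)$ when $\nu\ge q$, and $u=\nu\wedge e$ otherwise. Suppose that $r'\ge q$. Then $g(r')\to_k g(r^-)$ by (G2), and $(a,u)\to_k g(r^-)$ by (G3) or (G4). We go back to $(a,u)$. Suppose instead that $r'<q$. We first reach a follower $x'$ of $w(r')$ with rank $k-1$. By (F3), $(a,\nu\wedge r')\to_k r'$. Lemma~\ref{lem:follow}(3) then gives $(a,u)\to_k x'$; its second clause applies when $\nu\ge q$. We go back from $x'$ to $(a,u)$. In both cases the result follows $w(r)$.

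Property (G1) is now clear. For (G2), by \eqref{eq:par} and (F2), it suffices to treat parent sources $(p,\nu)$ with $p\ge q$. These are preserved at forward moves by (G1), and at returns by construction.

For (G3), let $z$ be the successor of $a$ on the $k$-chain of $r$, so that $(a,u\wedge z)\to_k z$. If $u\ge z$, then $(a,r)\to_k r$ by (F2), and Lemma~\ref{lem:follow}(3) applies. If $u<z$, then $z>q$, and the $k$-parent source of $z$ is $(a,\nu)$ with $\nu\ge u\ge q$. We have $(a,g(\nu))\to_k g(z)$. For a forward move $z$ this follows from (G1) and Lemma~\ref{lem:follow}(1), and for a return it holds by construction. Finally $g(z)\to_k g(r)$ by (G2).
\end{proof}

\begin{corollary}\label{cor:graft}
Let $h$ realize $A$, and let $b$ be a node with $h(b)\ge e$. Assume that $h(a)\le e$ for all $a<b$, and that $h(a)$ is old for $a\in\ctx(b)$. If $x$ follows $w(h(b))$, then there is a realization that sends $b$ to $x$ and agrees with $h$ on all nodes that are not $\ge b$.
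\end{corollary}

\begin{proof}
Use $g\circ h$ on the nodes $\ge b$, where $q=h(b)$. Condition (R1) holds because $g$ preserves forward moves, (R2) holds by (G2)--(G4), and (R3) holds by (G5).
\end{proof}

\begin{corollary}\label{cor:bound}
For each $B$ and $\ell$ there is $d$ with the following property. If $A\preceq B$ and $A$ has root world $c_0,\dots,c_\ell$, then some realization sends $c_\ell$ to a position of depth at most $d$.
\end{corollary}

\begin{proof}
Apply Corollary~\ref{cor:graft} and Lemma~\ref{lem:short} to $c_0,\dots,c_\ell$ in turn. For $c_0$, let $e$ be the root. For $c_{i+1}$, let $e$ be the successor of $h(c_i)$ towards $h(c_{i+1})$.
\end{proof}

\section{Linearity of the consistency strength ordering}

\begin{lemma}\label{lem:trans}
The relation $\preceq$ is transitive.
\end{lemma}

\begin{proof}
Let $h$ realize $B$ in $U(C)$. To each position $q$ of $U(B)$ we assign a realization $h_q$ of $B$ in $U(C)$, and we put $H(q)=h_q(\kappa(q))$. We ensure that $h_q(b)=H(q[b])$ for $b\le\kappa(q)$, and that $H$ preserves order, contexts and flows.

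At the root take $h$. At a forward move from $q$ to $r$, take $h_r=h_q$. Let $r$ be a return $(a,k)$ from $q$, with version $\nu$. Go back from $H(q)$ to $(H(a),H(\nu))$, obtaining $z$. Then $z$ follows the empty route for $e=H(a)$. Corollary~\ref{cor:graft}, applied to $h_a$ and the node $\kappa(a)$, gives $h_r$ with $H(r)=z$. In both cases the flows from the parent sources of $r$ are preserved. By \eqref{eq:par} and (F2), so are all flows into $r$.

If $u\le s(q)$, then $H(u)\le s(H(q))$. When $s(q)=q$, this holds because (R1) for $h_q$ gives $s(H(q))=H(q)$. Otherwise it holds by (R3) for $h_q$. Hence $H$ carries realizations in $U(B)$ to realizations in $U(C)$.
\end{proof}

To \emph{walk} a part of $B$ from a position $z$ is to map each of its nodes to the position reached from $z$ by the corresponding forward moves. Together with the spine of $z$, such a map satisfies (R1)--(R3).

\begin{lemma}\label{lem:down}
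If $A$ has type I or II, then $A[n]\preceq A$ for all $n$.
\end{lemma}

\begin{proof}
Walk $A$ from the root of $U(A)$. This defines the realization on the part common to $A$ and $A[n]$.

For type I, let $e$ be the image of $c_\ell$. We show by induction on $n$ that a copy of $\Delta_n$ can be realized at any $z$ with $e\to_k z$. Go back from $z$ to $e$, obtaining a copy $e'$ of $e$ with $z\to_{k-1}e'$. Walk the diamonds at $c_\ell$ from $e'$. The ranks from the seat hold at $z$ once they are capped at $k-1$. The ranks from $c_0,\dots,c_{\ell-1}$, and condition (R3), hold because $z\le e'$. Each target is sent to a position $x$ with $e\to_k x$, so the induction hypothesis handles the diamonds attached to it. Finally take $z=e$.

For type II, send each new node $c'$ to the image $c$ of $c_{\ell-1}$, and keep the images of the other nodes. Conditions (R1)--(R3) hold by (F1) and because $s(c)=c$.
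\end{proof}

The next two lemmas give the converse in the limit.

\begin{lemma}\label{lem:limI}
If $A$ has type I and $A[n]\preceq B$ for all $n$, then $A\preceq B$.
\end{lemma}

\begin{proof}
Take $d$ from Corollary~\ref{cor:bound}, and let $n>(d+1)(|B|+1)$. Let $h$ realize $A[n]$ so that $e=h(c_\ell)$ has depth at most $d$. As before, positions before $e$ are old. Call a position after $e$ a \emph{cut} if its $k$-parent is old or does not exist.

\medskip\noindent\emph{Claim.} A sequence $e=z_0,z_1,\dots$ in which $z_{i-1}=p_{k-1}(z_i)$ contains fewer than $n$ cuts.

\medskip
By (F3), the last old position on the $k$-chain of $z_i$ can only decrease or disappear as $i$ grows. So the sequence splits into at most $d+1$ segments, on each of which this position is a fixed $\rho$ or does not exist. It suffices to show that a segment contains at most $|B|+1$ cuts.

By the definition of the moves, each $z_i$ with $i\ge1$ falls under one of two cases:
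\begin{itemize}
\item[($\alpha$)] it is a forward move, and $z_{i-1}$ is on its spine;
\item[($\beta$)] it is a return, and its original $a$ satisfies $a\to_k z_{i-1}$.
\end{itemize}
Let $z_c$ be a cut in the segment. Its $k$-parent is $\rho$ if $\rho$ exists. If $z_c$ is a return, then $\rho$ exists and is its original. We show that each $z_i$ in the segment with $i\ge c$ satisfies one of the following:
\begin{itemize}
\item[(i)] $z_c$ is a forward move and $\kappa(z_i)\ge\kappa(z_c)$;
\item[(ii)] $\rho$ exists, and all old positions on the spine of $z_i$ precede $\rho$.
\end{itemize}
This holds for $i=c$. In case ($\alpha$), each alternative passes from $z_{i-1}$ to $z_i$. In case ($\beta$) with $a\ge z_c$, the position $a$ is a member of the sequence, and each alternative passes from $a$ to $z_i$. In case ($\beta$) with $a<z_c$, law (F3) gives $a\to_k z_c$. So $a\le\rho$, and (ii) holds.

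Let $z_j$ be the next cut after $z_c$ in the segment. Suppose that it is a forward move. If $\rho$ exists, it lies on the spine of $z_j$. So (ii) fails for $z_j$, and hence for $z_{j-1}$. By (i), $z_c$ is a forward move and $\kappa(z_j)>\kappa(z_c)$.

Suppose that $z_j$ is a return. Its $k$-parent is old and its $(k-1)$-parent is not, so it is the return $(\rho,k)$ from $z_{j-1}$. Follow the $k$-chain of $z_{j-1}$ downwards. It does not reach an old position from a position after $z_c$, since there are no cuts in between. It does not skip to a position in $[e,z_c)$, since by (F3) that position would be on the $k$-chain of the cut $z_c$. So it passes through $z_c$, and $z_c$ is the successor of $\rho$ on it. By the proviso on returns, $z_c$ is not a copy of $\rho$. Hence $z_c$ is a forward move.

Thus all cuts of the segment, except possibly the last, are forward moves, and their kinds strictly increase. This proves the claim.

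\medskip
If a node $u$ of $A[n]$ carries a copy of $\Delta_{i+1}$, then it carries the diamonds $D^i$. Each target $u'$ of these carries $\Delta_i$ and satisfies $h(u)\to_{k-1}h(u')$. Start at $c_\ell$, and pass from $u$ to such a target $u'$ as long as we can choose one whose $(k-1)$-chain contains a cut after $h(u)$. By the claim, we stop after fewer than $n$ steps. So we find a node $u$, carrying some $\Delta_{i+1}$, for which no target of the $D^i$ has such a cut.

For each of these targets $u'$, follow $k$-parents down from $h(u')$. As we meet no cut after $h(u)$, we reach a position $v_{u'}$ with $e\le v_{u'}\le h(u)$ and $v_{u'}\to_k h(u')$. By (F3), $v_{u'}\to_k h(u)$. Let $v$ be the earliest of the $v_{u'}$. They all lie on the $k$-chain of $h(u)$, so
\[e\le v,\qquad v\to_k h(u),\qquad v\to_k h(u')\text{ for all these targets }u'.\]

We now realize $A$. Send $c_\ell$ to $v$. Send each diamond at $c_\ell$ as $h$ sends its counterpart at $u$, which is $D^i$ or a member of $\Delta_0$. Keep $h$ on the rest. Condition (R1) holds since $v\ge e$. The ranks $k$ from $c_\ell$ hold by the choice of $v$, and the smaller ranks from $c_\ell$ hold by (F2). The ranks from $c_0,\dots,c_{\ell-1}$, and condition (R3), hold since $v\le h(u)$.
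\end{proof}

\begin{lemma}\label{lem:limII}
If $A$ has type II and $A[n]\preceq B$ for some $n>\mu$, then $A\preceq B$.
\end{lemma}

\begin{proof}
Let $h$ realize $A[n]$, and put $e=h(c_{\ell-1})$. By Lemma~\ref{lem:copy}(1), each new node $c'$ is sent to a copy of $e$. For the diamond $E^n$, this copy $q$ has $e\le s(q)$. That is possible only if an $\in$-edge leaves $\kappa(e)$. Let $y$ be the forward move from $e$ along this edge. We send $c_\ell$ to $y$, and keep $h$ on the part common to $A$ and $A[n]$.

Let $D$ be a diamond at $c_\ell$, with world $x_1,\dots,x_j$, and let $q$ be the image of the node $c'$ of $D^n$. The route of $q$ is empty. So Proposition~\ref{prop:sim} gives a map $g$ with $g(q)=e$, which sends the $\in$-move from $q$ to the move from $e$ to $y$. We map $D$ by $g\circ h$. Then $y\le g(h(x_1))$, and (R1) holds.

For a rank $m$ from $c_i$ to a node $x$ of the world of $D$, where $i<\ell$, we have $(h(c_i),e)\to_m h(x)$. By (G4) and (F4), $(h(c_i),y)\to_m g(h(x))$, as required. The ranks from $c_\ell$ are $0$. The inner ranks hold by (G2) and (G3), since $c'$ is sent to $e$. Condition (R3) for the inner worlds holds by (G5).

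Finally, let $z=g(h(x_j))$. By (G5), $e\le s(z)$. Now $s(z)$ is either $z$ or a position left towards $z$ by a $\Diamond$-edge, whereas $e$ is left towards $z$ by an $\in$-edge. So $y\le s(z)$.
\end{proof}

We now measure formulas by their ordinals. All the theories $A^*$ are true, by Proposition~\ref{prop:range}. The ordinal of a $\Pi^1_1$-sound c.e.\ extension of $\ACA$ is an $\varepsilon$-number, so we may define $o(A)$ by
\[|A^*|=\varepsilon_{o(A)}.\]

\begin{lemma}\label{lem:ord}
If $A$ has type I or II, then $o(A)=\sup_n o(A[n])$. If $A$ has type III, then $o(A)$ is the least ordinal above the ordinals $o(A_i)$ of its bodies.
\end{lemma}

\begin{proof}
The first statement follows from Corollary~\ref{cor:red}, Lemma~\ref{lem:down} and Proposition~\ref{prop:sound}. For the second, the case without bodies is $|\ACA|=\varepsilon_0$. Otherwise let $\gamma=\max_i|A_i^*|$. Let $L$ be the sum of all primitive recursive linear orders that some $A_i^*$ proves to be well-ordered. Then $L$ has order type $\gamma$. By the Kleene--Brouwer normal form, $A^*$ is $\ACA$ plus the statement that $L$ is well-ordered. By the relativized form of Gentzen's analysis (see \cite{PW}), the ordinal of this theory is the least $\varepsilon$-number above $\gamma$.
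\end{proof}

\begin{lemma}\label{lem:desc}
If $\alpha<o(B)$, there is a formula $B'\preceq B$ of type III with a body $C$ such that $\alpha\le o(C)<o(B)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ord}, we can pass to reducts with ordinal above $\alpha$ until we reach type III. Then use Lemmas~\ref{lem:trans} and~\ref{lem:down}, noting that $B\preceq B$.
\end{proof}

\begin{theorem}\label{thm:main}
If $o(A)\le o(B)$, then $A\preceq B$.
\end{theorem}

\begin{proof}
We use lexicographic induction on the triple $(o(A),\ell,k)$, for all $B$ at once. If $A$ has type I or II, the induction hypothesis gives $A[n]\preceq B$ for all $n$. Lemma~\ref{lem:limI} or Lemma~\ref{lem:limII} then applies.

Let $A$ have type III. If it has no bodies, there is nothing to prove. Otherwise apply Lemma~\ref{lem:desc} with $\alpha=\max_i o(A_i)$. By the induction hypothesis, $A_i\preceq C$ for all $i$. No flow of positive rank leaves the root of $B'$. Hence the positions of $U(B')$ from the forward move into $C$ onwards form a tree isomorphic to $U(C)$. The function $s$ is defined on all of them, and it agrees with that of $U(C)$ wherever the latter is defined. Send the root of $A$ to the root of $U(B')$, and realize the $A_i$ in this subtree. This gives $A\preceq B'\preceq B$.
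\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose that $o(A)\le o(B)$. By Theorem~\ref{thm:main} and Proposition~\ref{prop:sound}, $\ACA$ proves $\Con(B^*)\to\Con(A^*)$ and $\RFN(B^*)\to\RFN(A^*)$, and each $\Pi^1_1$ theorem of $A^*$ is a theorem of $B^*$. So $o(A)=o(B)$ gives case 3. If $o(A)<o(B)$, then $o(\Diamond A)\le o(B)$. Since $\RFN(A^*)$ is a $\Pi^1_1$ theorem of $(\Diamond A)^*$, we get case 1. Case 2 is symmetric. The cases are mutually exclusive by G\"odel's second incompleteness theorem. For the same reason, $B^*\vdash\Con(A^*)$ holds only in case 1. So consistency strength is the ordering by $o$.

The relation $\preceq$ is computably enumerable, since $U(B)$ is computable and realizations are finite. By Proposition~\ref{prop:sound} and Theorem~\ref{thm:main}, $A\preceq B$ holds exactly when $o(A)\le o(B)$. So it fails exactly when $\Diamond B\preceq A$, and it is decidable.
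\end{proof}

\section{An ordinal notation system for second-order arithmetic}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Lemma~\ref{lem:desc} and induction on $o(B)$, every ordinal below $o(B)$ is a value of $o$. So $o(A)$ is the position of $A$ in the ordering, and $|A^*|=\varepsilon_{o(A)}$ by definition.

The theory $A^*$ proves $\RFN(C^*)$ whenever $o(C)<o(A)$. Conversely, by repeated use of Corollary~\ref{cor:red}, each $\Pi^1_1$ theorem of $A^*$ is provable from a formula of type III with ordinal at most $o(A)$. The theory of that formula is axiomatized over $\ACA$ by such sentences $\RFN(C^*)$.

Let $\Lambda$ be the order type. It is a limit ordinal, since $o(\Diamond A)=o(A)+1$. By Proposition~\ref{prop:range}, $\varepsilon_\Lambda=|\ZZ|=|\ZZ_2|$. The theory $\ZZ_2$ proves that $X\mapsto\varepsilon_X$ preserves well-orders, so $|\ZZ_2|$ is a fixed point of $\alpha\mapsto\varepsilon_\alpha$. Hence $\Lambda=|\ZZ_2|$.
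\end{proof}

The last step applies equally to $\Pi^1_m\text{-}\mathsf{CA}_0$, which has the same $\Pi^1_1$ theorems as $S_m^*$.

\begin{corollary}
The formulas of the calculus, ordered by $\preceq$ and taken up to mutual realizability, form a computable well-ordering of type $|\ZZ_2|$. For $m\ge1$, the formulas strictly below $S_m$ form an initial segment of type $|\Pi^1_m\text{-}\mathsf{CA}_0|$.
\end{corollary}

\section{Conclusion and future work}

Our decision procedure is a search for a realization, and we have no bound on its length. An explicit recursion for comparing formulas would give such a bound, and it would be a first step towards a comparison with the notations of \cite{Ar}. We have also treated only closed formulas, and have defined derivability through $U(B)$. A sequent axiomatization with propositional variables remains to be found.

Finally, Sections 4 and 5 use little about second-order arithmetic beyond compactness and \eqref{eq:con}. To extend the method to set theory, the missing ingredient appears to be an analogue of Lemma~\ref{lem:redII} for models that contain all subsets of their elements.

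\end{document}
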